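\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Tail}{Tail}

\title{H\"older continuity of the gradient for nonlinear fractional equations\\ in the Heisenberg group and in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
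We prove that fractional $p$-harmonic functions on the Heisenberg group, and on every Carnot group, have a H\"older continuous horizontal gradient for all $s\in(0,1)$ and $p\in(1,\infty)$, when the kernel comes from a smooth homogeneous norm. For a bounded datum and an arbitrary homogeneous norm, the same conclusion holds if and only if $sp>p-1$. The sharp range is also found for H\"older continuous data. When $sp\le p-2$, the derivatives of fractional $p$-harmonic functions in all directions are H\"older continuous.

\medskip\noindent\textbf{Keywords:} fractional $p$-Laplacian, Heisenberg group, Carnot groups, gradient regularity, Liouville theorem.
\end{abstract}

\section{Introduction}

This paper concerns the differentiability of the weak solutions to
\begin{equation}\label{problem}
\cL u=f\quad\text{in }\Omega,
\end{equation}
where $\Omega$ is an open subset of the Heisenberg group $\Hn$, or of any Carnot group $\G$, and
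\[
\cL u(x)=P.V.\int_{\G}|u(x)-u(y)|^{p-2}\big(u(x)-u(y)\big)K(y^{-1}x)\,dy .
\]
Here $s\in(0,1)$, $p>1$, and $K=d_{\rm o}^{-Q-sp}$, with $Q$ the homogeneous dimension and $d_{\rm o}$ a homogeneous norm. The model case is the Kor\'anyi gauge on $\Hn$, which for $p=2$ gives the conformally invariant fractional sublaplacian. All the definitions are collected in Section~\ref{sec_prel}.

Manfredini, Palatucci, Piccinini and Polidoro \cite{MPPP} proved that in $\Hn$, for bounded $f$, weak solutions are locally bounded and H\"older continuous with a small exponent. Their work extends the Euclidean theory of \cite{DKP}. It has been followed by Harnack inequalities \cite{PP}, by H\"older estimates for general growth, double phase and parabolic problems \cite{FZ,FZZ,Kar}, and by the equivalence of weak and viscosity solutions \cite{MT}. We know of no result on the continuity of the gradient for $p\ne2$ in a noncommutative group. For the local $p$-Laplacian in $\Hn$, the horizontal gradient is H\"older continuous for every $p>1$; see Mukherjee and Zhong \cite{MZ}.

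In $\R^n$ much more is known. Explicit H\"older exponents were found in \cite{BLS}, and Lipschitz bounds in \cite{BT,BS1}. Giovagnoli, Jesus and Silvestre \cite{GJS} proved $C^{1,\alpha}$ regularity for $f=0$ and $2\le p<2/(1-s)$. The singular case was treated by Zhang \cite{Zh} for $sp>p-1$ and by Biswas and Sen \cite{BS2} for all $s$. Lee, Ok and Song \cite{LOS} covered the whole range of $s$ and $p$. For nonzero data see \cite{GJ,BS2}.

These gradient estimates rest on the equation for the difference quotients of $u$. In a group, horizontal derivatives come from right translations, which do not commute with $\cL$. Left translations do commute with $\cL$, but the derivatives they generate include vertical ones, which a horizontal Lipschitz bound does not control.

We now state the results. Balls and H\"older seminorms $[\,\cdot\,]_{\alpha}$ refer to the Carnot--Carath\'eodory distance, and $[f]_{0}$ means $\osc f$. As in \cite{MPPP}, we set
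\[
\Tail(u;x_0,R)=\Big(R^{sp}\int_{\G\setminus B_R(x_0)}|u(y)|^{p-1}d(x_0,y)^{-Q-sp}\,dy\Big)^{\frac1{p-1}} .
\]

\begin{theorem}[\textbf{H\"older continuity of the horizontal gradient}]\label{thm1}
Let $s\in(0,1)$, $p\in(1,\infty)$ and $\gamma\in[0,1]$ satisfy
\begin{equation}\label{range}
sp+\gamma>p-1 .
\end{equation}
If $\gamma>0$, assume that $K\in C^{0,\gamma}_{\rm loc}(\G\setminus\{0\})$. There are $\alpha\in(0,1)$ and $C$, depending only on $\G,K,s,p,\gamma$, with the following property. If $u$ is a weak solution to \eqref{problem}, $B_{2r}=B_{2r}(x_0)\Subset\Omega$ and $[f]_{\gamma,B_{2r}}<\infty$, then
\[
r\|\nabla_{\!H}u\|_{L^\infty(B_r)}+r^{1+\alpha}[\nabla_{\!H}u]_{\alpha,B_r}
\le C\Big(\|u\|_{L^\infty(B_{2r})}+\Tail(u;x_0,2r)+\big(r^{sp+\gamma}[f]_{\gamma,B_{2r}}\big)^{\frac1{p-1}}\Big).
\]
\end{theorem}

With $\gamma=0$ the hypotheses are those of \cite[Theorem 1.2]{MPPP}: a bounded datum and any homogeneous norm. Thus, for $sp>p-1$, the conclusion $u\in C^{0,\alpha}_{\rm loc}$ of that theorem becomes $u\in C^{1,\alpha}_{\rm loc}$. The assumption on $K$ holds with $\gamma=1$ if $d_{\rm o}$ is smooth away from the origin, or if it is symmetric and satisfies the triangle inequality. For such norms and $f=0$, Theorem~\ref{thm1} covers $sp>p-2$, and in particular all $p\le2$. In the remaining range we obtain more.

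\begin{theorem}[\textbf{H\"older continuity of the full gradient}]\label{thm2}
Let $sp\le p-2$, let $d_{\rm o}$ be smooth away from the origin, and let $u$ be a weak solution to \eqref{problem} with $f=0$. Then $u\in C^1(\Omega)$ in the Euclidean sense. If $0<\alpha<\min\{1,p-2\}$, $X$ is a left-invariant vector field in the $i$-th layer, and $B_{2r}=B_{2r}(x_0)\Subset\Omega$, then
\[
r^i\|Xu\|_{L^\infty(B_r)}+r^{i+\alpha}[Xu]_{\alpha,B_r}\le C\big(\|u\|_{L^\infty(B_{2r})}+\Tail(u;x_0,2r)\big),
\]
where $C$ depends only on $\G,K,s,p,\alpha,X$.
\end{theorem}

\begin{corol}
If $d_{\rm o}$ is smooth away from the origin, the estimate of Theorem~\ref{thm1} holds for $f=0$ on every Carnot group, for all $s\in(0,1)$ and $p\in(1,\infty)$.
\end{corol}

Condition \eqref{range} cannot be relaxed. For related Euclidean examples see \cite{BLS,GJ}.

\begin{prop}[\textbf{Optimality}]\label{prop_sharp}
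Let $\gamma\in[0,1)$ and $sp+\gamma\le p-1$. For every $\G$ and $d_{\rm o}$ there is a bounded weak solution to \eqref{problem} in $B_{1/4}$, with $[f]_{\gamma,B_{1/4}}<\infty$, whose horizontal gradient does not exist at the origin.
\end{prop}

The main step towards Theorem~\ref{thm1} is a Liouville theorem: entire solutions with uniformly bounded oscillation on unit balls are affine in the horizontal variables (Theorem~\ref{thm_liouville}). We remove the vertical variables one layer at a time. The idea of maximizing a central increment goes back to the Choquet--Deny theorem \cite{CD}. Here it is carried out in the weak formulation, using the polynomial growth of the group. The Liouville theorem and an improvement of flatness then give both the Lipschitz bound and the gradient estimate.

Several other ingredients have Euclidean precedents. The level set argument of Section~\ref{sec_holder} is De Giorgi's, in the nonlocal form of \cite{CCV,DKP}. Estimates uniform in a slope appear in \cite{IS}, and regularity of flat solutions in \cite{Sav}. The blow-up with iterated differences in Section~\ref{sec_flat} follows \cite{RS}. The alternative between small and large slopes is used in \cite{GJS}. Zhang \cite{Zh} combines affine approximation with a Liouville theorem, proved by a strong minimum principle and integration along the direction of the maximal gradient; the proof of Theorem~\ref{thm_liouville} has the same structure once the vertical variables are removed. For $sp\le p-2$ we use the monotonicity of the exterior integral and a count of annuli, as is done in \cite{LOS}.

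Some questions are left open.

$\bullet$ The exponent in Theorem~\ref{thm1} comes from a compactness argument, and we do not know its best value.

$\bullet$ We do not reach the endpoint $\alpha=\min\{1,p-2\}$ in Theorem~\ref{thm2}. In $\R^n$ it is attained, and it is optimal for $2<p<3$ \cite{LOS}.

$\bullet$ We do not prove continuity of the vertical derivatives for $sp>p-2$, nor do we follow the constants as $s\to1$.

\medskip
\emph{Plan of the paper.} Section~\ref{sec_prel} fixes the setting. Sections~\ref{sec_holder}, \ref{sec_flat} and~\ref{sec_liouville} contain the three tools: a uniform H\"older estimate, the improvement of flatness, and the Liouville theorem. Theorem~\ref{thm1}, Theorem~\ref{thm2} and Proposition~\ref{prop_sharp} are proved in the last three sections.

\section{Preliminaries}\label{sec_prel}

The letters $c,C$ denote positive constants that may change from line to line. A radius is \emph{dyadic} if it is an integer power of $2$. Suprema and oscillations of measurable functions are essential ones.

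\subsection{Carnot groups}
We refer to \cite{BLU} for the following facts. We identify $\G$ with its Lie algebra $V_1\oplus\dots\oplus V_\iota$ through the exponential map, and $V_1$ with the Euclidean space $\R^{n_1}$. We write $\Phi_r$ for the dilations, $\nabla_{\!H}$ for the horizontal gradient, and $\|x\|$ for a Euclidean norm on $\G$. The Carnot--Carath\'eodory distance $d$ is left-invariant and geodesic. We put $|x|=d(0,x)$ and $B_r=B_r(0)$, so that $|B_r|=r^Q|B_1|$.

The subgroups $\G_i=V_i\oplus\dots\oplus V_\iota$ are normal, $\G_{\iota+1}=\{0\}$, and $[\G,\G_i]\subset\G_{i+1}$. Hence
\begin{equation}\label{central}
u(zx)=u(xz)\quad\text{if $z\in V_i$ and $u$ is $\G_{i+1}$-invariant.}
\end{equation}
Moreover $|z^j|=|j|^{1/i}|z|$ for $z\in V_i$ and $j\in\mathbb Z$.

The projection $x\mapsto\bar x\in\R^{n_1}$ is a homomorphism, and $|\bar x|\le|x|$ with equality on $V_1$. We call $\ell(x)=\ell(0)+\xi\cdot\bar x$ an \emph{affine function with slope $\xi$}. Note that $\|\ell\|_{L^\infty(B_r)}=|\ell(0)|+r|\xi|$. A slope is \emph{admissible} if $2^{-7}\le|\xi|\le2^7$.

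The projection of the Haar measure on $B_\tau(y)$ has density at most $C\tau^{Q-n_1}$. Let $u$ be a $C$-Lipschitz function of $\bar x$ with $\partial_eu\ge c$ on this ball, for some unit vector $e$. Then $|\{x\in B_\tau(y):|u(x)-u(y)|\le\theta\tau\}|\le C\theta\tau^Q$ for all $\theta>0$. Therefore
\begin{equation}\label{strip}
c\tau^{Q+p-2}\le\int_S|u(x)-u(y)|^{p-2}dx\le C\tau^{Q+p-2}\quad\text{if }S\subset B_\tau(y),\ |S|\ge\tfrac14|B_\tau| .
\end{equation}
This applies in particular to affine functions with admissible slope.

\subsection{The setting of the problem}
A homogeneous norm is a continuous function $d_{\rm o}$, positive away from $0$, with $d_{\rm o}\circ\Phi_r=r\,d_{\rm o}$. It is comparable to $|\cdot|$. The weak formulation only involves the symmetric part of the kernel, so throughout the paper
\[
K(z)=\tfrac12\big(d_{\rm o}(z)^{-Q-sp}+d_{\rm o}(z^{-1})^{-Q-sp}\big).
\]
We write $J(t)=|t|^{p-2}t$ and $\delta v=v(x)-v(y)$. Inside integrals, $d$ stands for $d(x,y)$ and kernels are evaluated at $y^{-1}x$. We often use that
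\begin{equation}\label{Jineq}
c\,(|a|+|t|)^{p-2}\le\frac{J(a+t)-J(a)}{t}\le C(|a|+|t|)^{p-2}.
\end{equation}
The space $W^{s,p}(D)$ consists of the $v\in L^p(D)$ with $\iint_{D\times D}|\delta v|^pK<\infty$.

\begin{defn}
Let $f\in L^\infty_{\rm loc}(\Omega)$. A \emph{weak solution} to \eqref{problem} is a function $u\in W^{s,p}_{\rm loc}(\Omega)\cap L^\infty_{\rm loc}(\Omega)$ such that $\int|u|^{p-1}(1+|y|)^{-Q-sp}dy<\infty$ and
\[
\tfrac12\iint J(\delta u)\,\delta\varphi\,K=\int f\varphi
\]
for all $\varphi\in W^{s,p}(\G)$ with compact support in $\Omega$.
\end{defn}

By mollification it suffices to test with smooth functions. The solutions considered in \cite{MPPP} belong to $W^{s,p}(\Hn)$ and are locally bounded by Theorem 1.1 there. They are therefore solutions in the above sense, up to a factor $2$ in $f$.

Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi(z^{-1})=\chi(z)$, $\chi=1$ on $B_{1/2}$, and support in $B_1$. Put $\chi_r=\chi\circ\Phi_{1/r}$ and $K_r=\chi_rK$. For an antisymmetric function $H(x,y)$ we define
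\[
\langle\cD_rH,\varphi\rangle=\tfrac12\iint H\,\delta\varphi\,K_r,\qquad \cL_ru=\cD_rJ(\delta u).
\]
The difference $\cD_RH-\cD_rH$ is the function $\int H(x,y)(K_R-K_r)\,dy$. By symmetry, $\cL_r\ell=0$ for affine $\ell$. Moreover
\begin{equation}\label{scaling}
\cL_R\big[A^{-1}u(x_0\Phi_r\,\cdot)\big]=r^{sp}A^{1-p}(\cL_{rR}u)(x_0\Phi_r\,\cdot).
\end{equation}

We say that $H$ \emph{follows} $v$ if $H\,\delta v\ge0$ and $H=0$ where $\delta v=0$. In this case let $\zeta=(v-k)_+$, and let $\phi\ge0$ be a Lipschitz cutoff. By antisymmetry, $\langle\cD_rH,\zeta\phi\rangle=\iint H_+\,\delta(\zeta\phi)K_r$. Since $\delta(\zeta\phi)=\phi(x)\delta\zeta+\zeta(y)\delta\phi$, we get
\begin{equation}\label{basic}
\int\phi\,E_k\le\langle\cD_rH,\zeta\phi\rangle+\iint H_+\,\zeta(y)\,|\delta\phi|\,K_r,
\qquad E_k(x):=\int H_+\,\delta\zeta\,K_r\,dy\ge0 .
\end{equation}

We also recall the iteration lemma \cite[Lemma 6.1]{Giu}. If $Z\ge0$ is bounded on $[\rho_0,\rho_1]$ and $Z(\rho)\le\frac12Z(\rho')+A(\rho'-\rho)^{-N}+B$ whenever $\rho<\rho'$, then $Z(\rho_0)\le C_N(A(\rho_1-\rho_0)^{-N}+B)$.

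\subsection{Long-range interactions}
Replacing $\gamma$ by $\min\{\gamma,p-1\}$ preserves the hypotheses of Theorem~\ref{thm1}. So we assume $\gamma\le\min\{1,p-1\}$, and we set
\[
\sigma=sp-p+2,\qquad\mu=sp+\gamma-(p-1)=\sigma+\gamma-1 .
\]
Condition \eqref{range} means $\mu>0$, and it implies $\sigma>0$. For $\gamma=0$ we read $0^\gamma$ as $1$.

\begin{lemma}\label{lem_tail}
Let $r\le r'\le2r$, $M\ge1$, $T=\cL_{r'}-\cL_r$, and let $K$ be as in Theorem~\ref{thm1}.

\textup{(a)} If $\osc_{B_{3r}}u\le Mr$, then $|\delta(Tu)|\le CM^{p-1}r^{-\mu}(d+|\delta u|)^\gamma$ on $B_r\times B_r$.

\textup{(b)} Let $\ell$ have admissible slope, and let $\rho\le r$, $\osc_{B_{3r}}v\le Mr$, $\osc_{B_\rho}v\le M\rho$. Then
\[
\osc_{B_\rho}T(\ell+v)\le C_Mr^{-\sigma}\Big[(\rho/r)^\gamma\osc_{B_{3r}}v+\osc_{B_\rho}v\Big].
\]
\end{lemma}

\begin{proof}
By scaling, $r=1$. The kernel $k=K_{r'}-K_1$ is bounded, $\gamma$-H\"older and supported in $B_2$. Part (a) follows, since $J$ is $\gamma$-H\"older on $[-M,M]$ with constant $CM^{p-1-\gamma}$.

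For (b), normalize $\ell(0)=v(0)=0$. Put $u=\ell+v$, $\eta=\osc_{B_{3}}v$, $a=-\ell(y)$ and $b=-v(y)$. As $T\ell=0$, for $x\in B_\rho$ we have
\begin{align*}
Tu(x)-Tu(0)={}&\int[J(a+b)-J(a)]\,[k(y^{-1}x)-k(y^{-1})]\,dy\\
&+\int[J(a+u(x))-J(a+\ell(x))]\,k(y^{-1}x)\,dy\\
&+\int\int_0^{b}[J'(a+t+u(x))-J'(a+t)]\,dt\;k(y^{-1}x)\,dy .
\end{align*}
The distribution of $a$ on $B_3$ has bounded density and bounded support, and $|b|\le\eta$. Also $J'\in L^1_{\rm loc}$, and $\|J'(\cdot+h)-J'\|_{L^1(I)}\le C|h|^{\min\{1,p-1\}}$ for bounded $I$ and $h$. Since $|u(x)|\le C\rho$, the three terms are bounded by $C\eta\rho^\gamma$, $C|v(x)|$ and $C\eta\rho^\gamma$, respectively.
\end{proof}

\section{Proof of a H\"older estimate uniform in the slope}\label{sec_holder}

We need De Giorgi's lemma for several equations, so we state it for a general $H$. Let $v$ be bounded on $B_2$, let $H$ follow $v$, and let $\cD_1H=g\in L^\infty(B_1)$. We assume that $\iint_{B_1\times B_2}|H|(|\delta v|+d)K_1<\infty$, and that $(v-k)_+\phi$ may be used as a test function. These qualitative conditions hold in all our applications, where either $v$ is smooth or $v$ and the functions defining $H$ lie in $W^{s,p}$. The quantitative conditions, with constants $C_0,q,a>0$, are the following.

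\begin{itemize}
\item[(H1)] For $y\in B_1$, $\tau\le1$ and $T\ge1$, we have $\int_{B_\tau(y)}\mathbf 1_{\{|\delta v|\le Td\}}|H|\,d\,K\,dx\le C_0T^q\tau^a$.
\item[(H2)] Let $x\in B_1$, $\tau\le\frac12$ and $0<t\le1$. If $S\subset B_\tau(x)$, $|S|\ge\frac12|B_\tau|$ and $v\le v(x)-t$ on $S$, then $\int_SHK\,dy\ge C_0^{-1}t^q\tau^{-a}$.
\end{itemize}

\begin{lemma}\label{lem_DG}
\textup{(i)} Suppose $\zeta=(v-k)_+\le2$ in $B_2$, and $g\le L-T$ on $B_1\cap\{v>k\}$, with $L,T\ge0$. Then for $0<\rho<\rho'\le1$,
\begin{equation}\label{cacc}
\int_{B_\rho}(E_k+T\zeta)\le C\big(L+(\rho'-\rho)^{-1-q}\big)\,|B_{\rho'}\cap\{v>k\}| .
\end{equation}
\textup{(ii)} There is $T_0$ such that, if $v\le1$ in $B_2$ and $g\le-T_0$ on $B_1\cap\{v>0\}$, then $v\le\frac12$ in $B_{1/4}$.

The constants $C$ and $T_0$ depend only on $\G,C_0,q,a$.
\end{lemma}

\begin{proof}
(i) Let $h=\rho'-\rho$. In \eqref{basic} take $0\le\phi\le1$ equal to $1$ on $B_\rho$, vanishing outside $B_{\rho+h/2}$, and $2/h$-Lipschitz. In the last integral of \eqref{basic} only pairs with $v(x)>v(y)>k$ contribute. For them $\delta v=\delta\zeta\le2$ and $\zeta(y)|\delta\phi|\le4d/h$. Also, one of $x,y$ lies in $B_{\rho+h/2}$.

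Where $\delta v\ge8d/h$ we have $d\le h/4$, so $x\in B_{\rho'}$. This part is at most $\frac12\int_{B_{\rho'}}E_k$. By (H1), applied at whichever of the two points lies in $B_{\rho+h/2}$, the remaining part is at most $Ch^{-1-q}|B_{\rho'}\cap\{v>k\}|$. The iteration lemma gives \eqref{cacc}.

(ii) Let $k_j=\frac12-2^{-j-2}$, $\rho_j=\frac14+2^{-j-2}$ and $A_j=B_{\rho_j}\cap\{v>k_j\}$. By \eqref{cacc} with $k=0$, we have $|A_0|\le C/T_0$. If $|A_j|>0$, define $\tau$ by $|B_\tau|=2|A_j|$. Suppose $\tau\le2^{-j-3}$. For $x\in A_{j+1}$ we then have $v\le k_j$ on at least half of $B_\tau(x)$. Thus (H2) gives $E_{k_j}(x)\ge C^{-j-1}\tau^{-a}$, and \eqref{cacc} yields
\[
|A_{j+1}|\le C^{j+1}|A_j|^{1+a/Q}.
\]
If $\tau>2^{-j-3}$, this inequality follows from $|A_{j+1}|\le|A_j|$. So $|A_j|\to0$ when $T_0$ is large.
\end{proof}

We apply the lemma to $\cM_rv:=\cD_rH$ in two cases.
\begin{itemize}
\item[(N)] $H=J(\delta v)$, so that $\cM_r=\cL_r$. Here we put $\e=0$ and $(b,o)=(p-1,sp)$.
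\item[(F)] $\sigma>0$, $\ell$ has admissible slope, $0\le\e\le1$, and $H=\e^{-1}[J(\delta\ell+\e\delta v)-J(\delta\ell)]$. Thus $\cM_rv=\e^{-1}\cL_r(\ell+\e v)$. For $\e=0$ we mean $H=J'(\delta\ell)\delta v$. Here we put $(b,o)=(1,\sigma)$.
\end{itemize}
By \eqref{Jineq} and \eqref{strip}, conditions (H1) and (H2) hold in both cases with uniform constants. One can take $q=\max\{1,p-1\}$ and $a=\min\{p-sp,sp,o\}$. Both cases are preserved by $v\mapsto-v$. Under $v\mapsto A^{-1}v\circ\Phi_r$, the parameter $\e$ becomes $\e A/r$, and the right-hand side is multiplied by $r^oA^{-b}$.

\begin{prop}\label{prop_holder}
Let $v\in W^{s,p}(B_2)$, with $v$ smooth in the linear case \textup{(F)}, $\e=0$. Suppose $\cM_1v=g\in L^\infty(B_1)$ and $\osc_{B_2}v\le L$, where $L\ge1$ and $L\e\le1$. Then
\begin{equation}\label{const}
\sup_{B_1}g\ge-C_L,\qquad\inf_{B_1}g\le C_L .
\end{equation}
If also $\osc_{B_1}g\le L$, then $|g|\le C_L$, and for $0<\tau\le\frac14$,
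\begin{equation}\label{three}
\iint_{B_{1/2}\times B_{1/2}}H\,\delta v\,K_1\le C_L,\qquad
\int_{B_{1/4}}\int_{B_\tau(y)}|H|\,d\,K\le C_L\tau^\kappa,\qquad
\osc_{B_\tau}v\le C_L(\tau+\e)^\kappa .
\end{equation}
The constants $\kappa>0$ and $C_L$ do not depend on $\e$ or $\ell$, and $\kappa$ does not depend on $L$.
\end{prop}

\begin{proof}
We may divide $v$ by $L$ and add a constant, so that $1\le v\le2$. If $\sup g=-T<0$, then \eqref{cacc} with $k=0$ bounds $T$. The same applies to $-v$, and \eqref{const} follows. The bound on $|g|$ is immediate, and \eqref{cacc} then gives the first estimate in \eqref{three}. By (H1), the second quantity in \eqref{three} is at most $C/T+CT^q\tau^a$ for every $T\ge1$. It remains to optimize in $T$.

For the last estimate, let $r_i=16^{-i}r_0$ and $\omega_i=16^{-i\kappa}$, with $r_0\le\frac1{10}$. We show that $\osc_{B_{4r_i}}v\le\omega_i$ for $i=0$ and for as long as $r_{i-1}\ge\e$. Assume this up to the index $i$, and let $r_i\ge\e$. After a change of sign, $v\le v_*+\omega_i/2$ on half of $B_{4r_i}$, where $v_*=\inf_{B_{4r_i}}v$. For small $\theta>0$ put
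\[
\tilde v=1+\frac{v\circ\Phi_{r_i}-v_*-\omega_i}{\theta\omega_i}.
\]
The new parameter satisfies $\tilde\e\le\theta$. We have $\tilde v\le1$ in $B_4$, and $\tilde v\le1-\frac1{2\theta}$ on half of $B_4$. Fix $a'\in(0,1]$ with $a'b<o$. If $\kappa$ is small in terms of $\theta$, the induction hypothesis gives
\[
\tilde v(y)\le1+\theta^{-1}\big((4|y|)^\kappa-1\big)\le2|y|^{a'}\qquad\text{for }4\le|y|<2/r_i .
\]
Let $x\in B_1$ with $\tilde v(x)>0$, and consider $\int\tilde H(x,y)(K_{1/r_i}-K_1)\,dy$. We estimate it by \eqref{Jineq} and \eqref{strip}. Its negative part is at most $C\sum_{j\ge0}2^{j(a'b-o)}\le C$. Its positive part is at least $c\theta^{-b}$, because $\delta\tilde v\ge\frac1{4\theta}$ on a subset of $B_4\setminus B_1(x)$ of measure at least $\frac14|B_4|$.

Also $|\cM_{1/r_i}\tilde v|\le C_Lr_i^o(\theta\omega_i)^{-b}\le1$, provided $\kappa b\le o$ and $r_0$ is small. Hence $\cM_1\tilde v\le C-c\theta^{-b}$ on $B_1\cap\{\tilde v>0\}$. We fix $\theta$ so that this is at most $-T_0$, then $\kappa$, then $r_0$. Lemma~\ref{lem_DG}(ii) gives $\osc_{B_{4r_{i+1}}}v\le(1-\theta/2)\omega_i$. This is at most $\omega_{i+1}$ if $\kappa$ is small.
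\end{proof}

In particular, weak solutions to \eqref{problem} are continuous in $\Omega$.

\begin{rem}\label{rem_compact}
Suppose that continuous functions $v_l$, with $v_l(0)$ bounded, satisfy the hypotheses of Proposition~\ref{prop_holder} around every point of $\G$ for large $l$, with locally uniform bounds. Assume that they are all of type (N), or all of type (F) with $0<\e_l\to0$ and convergent slopes. By the last estimate in \eqref{three}, a subsequence converges locally uniformly to a continuous function $v$.

Away from the diagonal, the functions $H_l$ converge a.e.\ and are locally uniformly integrable. Near the diagonal we have the second estimate in \eqref{three}. Hence, for each $R$, $\cM_Rv_l\to\cM_Rv$ weakly$^*$ in $L^\infty_{\rm loc}$. In case (N), $v\in W^{s,p}_{\rm loc}$ by the first estimate in \eqref{three}. In case (F), the limit operator is the linear one, which we denote by $\cM^0_R$. It acts on continuous functions by $\langle\cM^0_Rv,\varphi\rangle=\int v\,\cM^0_R\varphi$.
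\end{rem}

\section{Proof of the improvement of flatness}\label{sec_flat}

In this section the hypotheses of Theorem~\ref{thm1} are in force, and $\alpha_0=\frac12\min\{1,\mu\}$. Given an admissible slope and $\beta\ge0$, let $\mathcal H_\beta$ be the space of continuous functions $w$ on $\G$ such that $\sup_{B_R}|w|=O(R^\beta)$ as $R\to\infty$, $\cM^0_Rw\in L^\infty_{\rm loc}$, and
\[
\lim_{R\to\infty}\osc_{B_\rho}\cM_R^0w=0\quad\text{for every }\rho .
\]
This space is invariant under left translations.

\begin{lemma}\label{lem_linear}
Every $v\in\mathcal H_{1+\alpha_0}$ is affine.
\end{lemma}

\begin{proof}
Let $w\in\mathcal H_\beta$ with $\beta\le1+\alpha_0<\sigma+\gamma$. Apply Lemma~\ref{lem_tail}(b) to $\ell+\e w$, divide by $\e$, and let $\e\to0$. Summing over $r=R,2R,4R,\dots$ gives, for $R\ge1$,
\[
\osc_{B_R}\cM_R^0w\le C\sum_rr^{-\sigma}\big[(R/r)^\gamma r^\beta+R^\beta\big]\le CR^{\beta-\sigma}.
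\]
Since $|\cM^0_{2R}w-\cM^0_Rw|\le CR^{\beta-\sigma}$ on $B_{2R}$, the same bound holds on $B_R(x)$ for every $x\in B_R$. Mollification by left translations commutes with $\cM_R^0$, so Proposition~\ref{prop_holder} applies to $w$. It gives $[w]_{\kappa,B_R}\le CR^{\beta-\kappa}$.

Suppose now that $w$ is $\G_{i+1}$-invariant and $z\in V_i$. By \eqref{central}, the function $w(z\,\cdot)-w=w(\cdot\,z)-w$ is $\G_{i+1}$-invariant and is $O(R^{\beta-\kappa})$ on $B_R$. So it vanishes if $\beta<\kappa$, and it belongs to $\mathcal H_{\beta-\kappa}$ otherwise. Iterating, we see that if $v$ is $\G_{i+1}$-invariant, then $j\mapsto v(xz^j)$ is a polynomial. Its growth is $O(|j|^{(1+\alpha_0)/i})$. For $i\ge2$ it is therefore constant, and $v$ is $\G_i$-invariant. Starting from $i=\iota$, we conclude that $v$ depends only on $\bar x$. For $i=1$ the polynomials have degree at most one. Thus $v$ is midpoint affine and continuous, hence affine.
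\end{proof}

Let $\cS(L)$ be the class of bounded continuous $u\in W^{s,p}(B_2)$ such that $\cL_1u=g\in L^\infty(B_1)$, with
\[
|\delta g|\le L(d+|\delta u|)^\gamma\quad\text{on }B_1\times B_1 .
\]

\begin{prop}\label{prop_flat}
For every $L$ there are $\e_0,C>0$ with the following property. Let $u\in\cS(L)$ and $\|u-\ell\|_{L^\infty(B_2)}\le\e\le\e_0$, where the slope $\xi$ of $\ell$ satisfies $2^{-6}\le|\xi|\le2^6$. Then there is $\xi_0$ such that, for $x\in B_1$,
\[
|u(x)-u(0)-\xi_0\cdot\bar x|\le C|x|^{1+\alpha_0},\qquad
|u(x)-u(0)-\xi\cdot\bar x|\le C\e^{\frac{\alpha_0}{1+\alpha_0}}|x| .
\]
\end{prop}

\begin{proof}
For dyadic $r\le2$, let $\ell_r$ be a best affine approximation of $u$ in $L^\infty(B_r)$. Put $e(r)=r^{-1}\|u-\ell_r\|_{L^\infty(B_r)}$. Then
\[
e(r)\le\e/r,\qquad e(r)\le2e(2r),\qquad\|\ell_r-\ell_{2r}\|_{L^\infty(B_r)}\le4re(2r).
\]
We claim that there is $N$ such that $\e\le N^{-2/\alpha_0}$ implies $e(r)\le Nr^{\alpha_0}$ for all dyadic $r\le2$. Since
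\begin{equation}\label{minsum}
\sum_{r\text{ dyadic}}\min\{Nr^{\alpha_0},\e/r\}\le C(N\e^{\alpha_0})^{\frac1{1+\alpha_0}},
\end{equation}
both conclusions follow from the claim by summing the differences $\ell_r-\ell_{2r}$.

Suppose the claim fails for $N=l$ and a function $u_l$, for all large $l$. Let $r_l$ be the largest dyadic radius with $e(r_l)>\eta_l:=l\,r_l^{\alpha_0}$. Then $r_l\to0$, and $e(r)\le\min\{4lr^{\alpha_0},\e/r\}$ for $r\ge r_l$. By \eqref{minsum}, $\sum_{r\ge r_l}e(r)\to0$. So $\eta_l\to0$, and the slope of $\ell_{r_l}$ is admissible for large $l$. Put
\[
v_l=\frac{(u_l-\ell_{r_l})\circ\Phi_{r_l}}{\eta_lr_l}.
\]
The distance of $v_l$ from the affine functions in $L^\infty(B_1)$ exceeds $1$. For $1\le R\le2/r_l$ we have $\|v_l\|_{L^\infty(B_R)}\le CR^{1+\alpha_0}$ and $\|\eta_lv_l\|_{L^\infty(B_R)}\le CR$.

We are in case (F), with parameter $\eta_l$. For $1\le\rho\le R\le1/(2r_l)$, the definition of $\cS(L)$, \eqref{scaling} and Lemma~\ref{lem_tail}(b) give
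\[
\osc_{B_\rho}\cM_Rv_l\le C\eta_l^{-1}r_l^\mu\rho^\gamma+C\sum_{r=R,2R,\dots}r^{-\sigma}\big[(\rho/r)^\gamma r^{1+\alpha_0}+\rho^{1+\alpha_0}\big]\le C\rho^\gamma R^{\alpha_0-\mu}.
\]
By Remark~\ref{rem_compact}, a subsequence converges locally uniformly to some $v\in\mathcal H_{1+\alpha_0}$ which is not affine. This contradicts Lemma~\ref{lem_linear}.
\end{proof}

\section{Proof of the Liouville theorem}\label{sec_liouville}

Write $\omega(r)=\sup\{|u(x)-u(y)|:d(x,y)\le r\}$. We call $u\in C(\G)\cap W^{s,p}_{\rm loc}(\G)$ an \emph{entire solution} if $\omega(1)<\infty$, $\cL_Ru\in L^\infty_{\rm loc}$, and
\[
\lim_{R\to\infty}\ \sup_{x\in\G}\ \osc_{B_1(x)}\cL_Ru=0 .
\]
Since $d$ is geodesic, $\omega(r)\le(1+r)\omega(1)$, and unit balls can be replaced by balls of any fixed radius. So this class is invariant under left translations, dilations and multiplication by constants. The first result holds for all $s$, $p$ and $d_{\rm o}$.

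\begin{prop}\label{prop_vertical}
Every entire solution depends only on $\bar x$ and is Lipschitz. If $\omega(r)=o(r)$ as $r\to\infty$, it is constant.
\end{prop}

\begin{proof}
Suppose that $u$ is $\G_{i+1}$-invariant, and let $z\in V_i$. By \eqref{central}, $w=u(z\,\cdot)-u=u(\cdot\,z)-u$ is bounded. Let $M=\sup w$. We claim that
\begin{equation}\label{nearmax}
\text{for all $\rho,\eta>0$ there is $x$ with $w\ge M-\eta$ on $B_\rho(x)$.}
\end{equation}
Granting this, a telescoping sum gives $jM\le\omega(j^{1/i}|z|)$ for all $j\ge1$. If $i\ge2$, then $M\le0$. The same holds for $z^{-1}$, so $u$ is $\G_i$-invariant. We descend in this way from $i=\iota$ to $i=1$. There we obtain $M\le\liminf_j\omega(j|z|)/j\le\omega(1)|z|$, which proves both assertions.

To prove \eqref{nearmax}, let $H=J(\delta[u(z\,\cdot)])-J(\delta u)$, which follows $w$. The function $\cL_Ru$ is $\G_{i+1}$-invariant too. Hence $\cD_RH=(\cL_Ru)(\cdot\,z)-\cL_Ru$ tends to zero uniformly as $R\to\infty$. Apply Proposition~\ref{prop_holder} to $u$ and to $u(z\,\cdot)$ around every point. It shows that $w$ is uniformly continuous. It also shows that, for each $R$, the function $\Gamma(y)=\int|H|\,d\,K_R\,dx$ has uniformly bounded integrals over unit balls.

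Suppose \eqref{nearmax} fails. By uniform continuity, every ball $B_{\rho+1}(x)$ contains a set of measure at least $c$ on which $w\le M-\eta/2$. Let $k\ge M-\eta/4$ and $\zeta=(w-k)_+$. If $\zeta(x)>0$ and $y$ lies in that set, then $H\ge c$ by \eqref{Jineq}. Therefore $E_k\ge2c_0\zeta$, with $c_0>0$ independent of $k$ and of $R\ge2(\rho+1)$. Fix $R$ so large that $|\cD_RH|\le c_0$.

Put $I(k,t)=\int_{B_t}(w-k)_+$. For $t\ge1$, use \eqref{basic} with a $1/t$-Lipschitz cutoff between $B_t$ and $B_{2t}$. By antisymmetry, the error term is at most $t^{-1}\int_{B_{2t}}\zeta\,\Gamma$, because on its domain of integration $\zeta(y)=\min\{\zeta(x),\zeta(y)\}$ and one of $x,y$ lies in $B_{2t}$. Thus
\[
c_0I(k,t)\le\frac1t\int_{B_{2t}}\zeta\,\Gamma .
\]
For $h>0$, uniform continuity gives $\zeta(y)\le C_h\int_{B_1(y)}(w-k+h)_+$. By Fubini's theorem,
\[
I(k,t)\le\frac{C_h}{t}\,I(k-h,3t).
\]
Apply this $Q+1$ times, starting from $k=M-\eta/8$, with $h=\eta/(8Q+8)$. We find $I(M-\eta/8,t)\le Ct^{-Q-1}t^Q$. Letting $t\to\infty$ gives $w\le M-\eta/8$, a contradiction.
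\end{proof}

\begin{theorem}[\textbf{Liouville theorem}]\label{thm_liouville}
Under the hypotheses of Theorem~\ref{thm1} on $s,p,\gamma,K$, every entire solution is affine.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop_vertical} we may regard $u$ as a function on $\R^{n_1}$, and assume that its Lipschitz constant is exactly $1$. Integrals are still taken over $\G$. There is a unit vector $e$ such that the supremum of $\partial_eu$ over the points of differentiability equals $1$. Put
\[
D(x,t)=\frac{u(x+te)-u(x-te)}{2t}.
\]
By Lemma~\ref{lem_tail}(a), summed over all large scales, every $1$-Lipschitz entire solution belongs to $\cS(L)$ for one fixed $L$.

\emph{Step 1: a large difference quotient forces flatness.} Suppose $D(0,1)\ge1-\eta$, and let $\rho=\sqrt\eta$. Then $u(y)\ge u(e)-|e-y|\ge u(0)+e\cdot y-2\eta-|y|^2/2$. Together with the analogous bound from $-e$, this gives
\[
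|u(y)-u(0)-e\cdot y|\le2\eta+|y|^2/2 .
\]
So for $|y_0|\le4\rho$, the function $\rho^{-1}u(y_0+\rho\,\cdot)$ is $20\rho$-close on $B_2$ to an affine function with slope $e$. We fix $\eta<10^{-3}$ so small that Proposition~\ref{prop_flat} applies and gives the following: $u$ is differentiable with $\partial_eu\ge\frac12$ on $\{|y|\le4\rho\}$, and
\[
|u(y)-u(0)-\nabla u(0)\cdot y|\le C|y|^{1+\alpha_0}\quad\text{for }|y|<\rho .
\]
If for some $x$ we have $D(x,t)\ge1-\eta$ for all $t>0$, we rescale this estimate and let $t\to\infty$. Then $u$ is affine.

Otherwise, at each point $x$ with $\partial_eu(x)>1-\eta$ there is a first $t$ with $D(x,t)=1-\eta$. After translating and dilating,
\begin{equation}\label{stop}
D(0,1)=1-\eta,\qquad D(0,\tfrac12)\ge1-\eta .
\end{equation}
We shall deduce that $\partial_eu(0)\le1-k/2$, with $k>0$ independent of the point. This contradicts the choice of $e$.

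For $0<t\le\eta/32$, put $w=t^{-1}(u(\cdot+te)-u)$ and $u_\lambda=u+\lambda tw$. Then $|w|\le1$, and
\[
H:=\frac{J(\delta u_1)-J(\delta u)}t=A\,\delta w,\qquad A=\int_0^1J'(\delta u_\lambda)\,d\lambda .
\]
For fixed $t$, we have $\cD_RH\to0$ uniformly as $R\to\infty$. All constants below are independent of $t$ and $R$.

\emph{Step 2: the long jumps.} We claim that there are $k,c>0$ such that
\begin{equation}\label{kill}
\int H(x,y)(K_R-K_\rho)\,dy\ge c\quad\text{if }x\in B_\rho,\ w(x)>1-k,\ R\ge6,
\end{equation}
and that the same $c$ works for all smaller $k$.

By \eqref{stop}, on one of the segments $[e/2,e]$ and $[-e,-e/2]$ the mean of $\partial_eu$ is at most $1-\eta$. Consider the cylinder of radius $\eta/32$ around that segment. Since $u$ is $1$-Lipschitz, the mean of $w$ on each parallel segment of the cylinder is at most $1-\eta/2$. So $w\le1-\eta/4$ on a subset of the cylinder of measure at least $c$. The points of $B_2$ that project onto this subset also have measure at least $c$.

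By \eqref{stop}, $|u(\lambda e)-u(0)-\lambda|\le2\eta$ for $|\lambda|\le1$. Hence at these points $y$ we have $\frac14\le|u(x)-u(y)|\le d\le3$. Thus $A\ge c$ there. For $k\le\eta/8$ it follows that
\begin{equation}\label{pos}
\int H_+(K_R-K_\rho)\,dy\ge c .
\end{equation}

Next, $\delta w\ge-k$. If $p\ge2$, then $H_-\le Ck\,d^{p-2}$. Since $\sigma>0$, the negative part of the integral in \eqref{kill} is at most $Ck$, and \eqref{kill} follows.

Let $p<2$, and set $P(y)=t^{-1}[J(u_1(x)-u(y))-J(u(x)-u(y))]$. Since $w(x)\ge\frac12$, \eqref{Jineq} gives
\[
H_-\le Ck(|\delta u|+kt)^{p-2}\le Ck^{p-1}(|\delta u|+t)^{p-2}\le Ck^{p-1}P .
\]
Let $\psi(y)=d^{-Q-sp}(\chi_R-\chi_\rho)(y^{-1}x)$, which is comparable to $K_R-K_\rho$. A right translation by $te\in V_1$ gives
\[
\Big|\int(H-P)\psi\,dy\Big|=\frac1t\Big|\int J(u_1(x)-u(y))\big[\psi(y\,(te)^{-1})-\psi(y)\big]dy\Big|
\le C\int_{d\ge\rho/4}d^{-Q-\sigma}dy\le C .
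\]
Consequently $\int H_-\psi\le Ck^{p-1}(1+\int H_+\psi)$. For small $k$, this and \eqref{pos} prove \eqref{kill}.

\emph{Step 3: the short jumps.} Letting $R\to\infty$ in \eqref{kill}, we get $\cD_\rho H\le-c$ on $B_\rho\cap\{w>1-k\}$. Put
\[
v=1-k^{-1}(1-w\circ\Phi_\rho)\le1,\qquad\tilde H(x,y)=\rho^{2-p}A(\Phi_\rho x,\Phi_\rho y)\,\delta v .
\]
Then $\cD_1\tilde H\le-c\rho^\sigma/k$ on $B_1\cap\{v>0\}$. By Step~1, each $u_\lambda$ is $1$-Lipschitz with $\partial_eu_\lambda\ge\frac12$ on $B_{2\rho}$. So \eqref{strip} shows that $\tilde H$ satisfies (H1) and (H2), with constants independent of $k$ and $t$. For small $k$, Lemma~\ref{lem_DG}(ii) gives $w(0)\le1-k/2$. Letting $t\to0$ concludes the proof.
\end{proof}

\section{Proof of the H\"older continuity of the horizontal gradient}\label{sec_grad}

Write $m(x,r)=r^{-1}\sup_{B_r(x)}|u-u(x)|$, so that $m(x,r)\le2m(x,r')$ for $r\le r'\le2r$. The previous two sections combine to show that a slope of definite size cannot grow much at smaller scales.

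\begin{lemma}\label{lem_key}
For every $L$ there are a dyadic $\tau\le\frac18$ and $C$ with the following property. Let $u\in\cS(L)$ and let $\rho\le\tau$ be dyadic. Suppose that $|\delta u|\le4(\rho+d)$ on $B_2\times B_2$ and $m(0,\rho)\ge\frac1{32}$. Then $m(0,r)\le m(0,\rho)+\frac14$ for all $r\le\rho$. Moreover, for some $\xi_0$ with $|\xi_0|\le C$,
\[
|u(x)-u(0)-\xi_0\cdot\bar x|\le C\rho^{-\alpha_0}|x|^{1+\alpha_0}\quad\text{in }B_\rho .
\]
\end{lemma}

\begin{proof}
Let $U=\rho^{-1}(u\circ\Phi_\rho-u(0))$, so that $|\delta U|\le4(1+d)$ on $B_{2/\rho}$. Let $|x_0|<1/(2\rho)$ and $1\le R\le1/(2\rho)$. By \eqref{scaling} and Lemma~\ref{lem_tail}(a),
\[
|\delta(\cL_RU)|\le C_LR^{-\mu}(d+|\delta U|)^\gamma\quad\text{on }B_1(x_0)\times B_1(x_0).
\]
In particular $U\in\cS(C_L)$. By Remark~\ref{rem_compact}, any sequence of such functions with $\rho\to0$ has a subsequence converging to an entire solution. This limit is affine by Theorem~\ref{thm_liouville}. So for every $\e>0$ there is $\tau$ such that $U$ is $\e$-close on $B_2$ to an affine function. The length of its slope differs by at most $2\e$ from $m(0,\rho)\in[\frac1{32},8]$. We choose $\e$ small and apply Proposition~\ref{prop_flat}.
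\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By translation and scaling, it suffices to prove the following. If $B_4\Subset\Omega$ and $\|u\|_{L^\infty(B_4)}+\Tail(u;0,4)+[f]_{\gamma,B_4}\le1$, then
\begin{equation}\label{goal}
|u(x)-u(0)-\xi_0\cdot\bar x|\le C|x|^{1+\alpha}\quad\text{in }B_4,\qquad\text{for some }|\xi_0|\le C .
\end{equation}
Indeed, $\xi_0=\nabla_{\!H}u(0)$. Comparing these expansions at two nearby points $x,y$ on $B_{2d(x,y)}(x)$ gives the H\"older bound.

\emph{Step 1: rescaling.} In $B_3$ we have $\cL_1u=g:=f-\int J(\delta u)(K-K_1)\,dy$, and $|\delta g|\le C(d+|\delta u|)^\gamma$. Let $\alpha_1=\mu/(2p-2)$. We claim that there is a fixed $L$ such that, for $x\in B_1$, dyadic $r\le\frac12$ and $M\ge r^{\alpha_1}$,
\begin{equation}\label{rescale}
\osc_{B_\rho(x)}u\le4M\rho\,(\rho/r)^{\alpha_1}\ \text{ for }r\le\rho\le2
\quad\Longrightarrow\quad\frac{u(x\Phi_r\,\cdot)}{Mr}\in\cS(L).
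\end{equation}
By \eqref{scaling}, the contribution of $g$ to $L$ is at most $Cr^\mu M^{1-p}\max\{1,M\}^\gamma\le C$. By Lemma~\ref{lem_tail}(a), the jumps of rescaled size $R=1,2,\dots,1/(2r)$ contribute at most $CR^{\alpha_1(p-1)-\mu}$ each. These terms are summable, which proves the claim. Let $\tau$ be given by Lemma~\ref{lem_key} for this $L$.

\emph{Step 2: the Lipschitz bound.} Let $\phi(x)=1-|x|$ and $M_0=128/\tau$. We claim that $m(x,r)\le M_0/\phi(x)$ for all $x\in B_1$ and dyadic $r\le1$. If not, let $r$ be the largest dyadic radius for which this fails at some point $x$. Put $M=M_0/\phi(x)$.

Let $\rho\le1$ be the largest dyadic radius with $m(x,\rho)\ge M/8$. Since $|u|\le1$, we have $\rho\le16/M$. Thus $R:=\rho/\tau\le\phi(x)/8$. Moreover $m(x,\rho)<M/4$, so $\rho>r$.

By the maximality of $r$, we have $m(y,\rho')\le2M$ for $y\in B_{2R}(x)$ and dyadic $\rho'\in[\rho,1]$. Hence $\tilde u=u(x\Phi_R\,\cdot)/(MR)$ satisfies $|\delta\tilde u|\le4(\tau+d)$ on $B_2\times B_2$. By \eqref{rescale}, $\tilde u\in\cS(L)$. Lemma~\ref{lem_key}, applied at the scale $\tau$, gives $m(x,r)\le M/2$. This is a contradiction. Therefore $u$ is $4M_0$-Lipschitz in $B_{1/2}$.

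\emph{Step 3: decay of the Lipschitz constant.} Let $\theta=\tau/16$. Choose $0<\alpha\le\min\{\alpha_0,\alpha_1\}$ with $\theta^\alpha\ge\frac12$. Put $r_j=\theta^j/8$ and $M_j=4M_0\theta^{j\alpha}$. Assume that
\begin{equation}\label{induct}
u\text{ is $M_i$-Lipschitz in $B_{3r_i}$ for all }i\le j,
\end{equation}
which is true for $j=0$. For $y\in B_{r_j}$, the hypothesis of \eqref{rescale} then holds with $(x,r,M)=(y,r_j,M_j)$. So $u(y\Phi_{r_j}\cdot)/(M_jr_j)$ belongs to $\cS(L)$ and is $1$-Lipschitz in $B_2$.

Suppose first that $m(0,\tau r_j)\ge M_j/32$. Then Lemma~\ref{lem_key} gives \eqref{goal} in $B_{\tau r_j}$, with $|\xi_0|\le CM_j$. Outside this ball, \eqref{goal} follows from \eqref{induct} and $|u|\le1$.

Suppose instead that $m(0,\tau r_j)<M_j/32$. Then $m(y,\tau r_j/2)<M_j/8$ for every $y\in B_{\tau r_j/2}$. Follow $m(y,\cdot)$ along the smaller dyadic radii. If it ever reaches $M_j/8$, then at the first such radius it is less than $M_j/4$. By Lemma~\ref{lem_key} it stays at most $M_j/2$ from there on. In either case $m(y,r)\le M_j/2$ for all $r\le\tau r_j/2$. So $u$ is $M_j/2$-Lipschitz in $B_{\tau r_j/4}$, and \eqref{induct} holds for $j+1$.

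If the first alternative never occurs, \eqref{induct} holds for all $j$. This gives \eqref{goal} with $\xi_0=0$.
\end{proof}

\section{Proof of the H\"older continuity of the full gradient}\label{sec_full}

In this section $sp\le p-2$ and $K$ is smooth away from the origin. We put $\nu=\min\{1,p-2\}$. We begin with two lemmas.

\begin{lemma}\label{lem_beta}
Let $u\in W^{s,p}(B_4)$, with $|u|\le1$ in $B_4$ and $|\cL_1u|\le L$ in $B_3$. Then $[u]_{\beta,B_{1/2}}\le C(L,\beta)$ for every $0<\beta<sp/(p-1)$.
\end{lemma}

\begin{proof}
Let $\phi(x)=1-|x|$. It suffices to find $l$ such that $\osc_{B_r(x)}u\le l\,(r/\phi(x))^\beta$ for all $x\in B_1$ and dyadic $r\le1$. Suppose that for each $l$ this fails for some $u_l$. Let $r_l$ be the largest dyadic radius at which it fails, say at the point $x_l$. Then $r_l/\phi(x_l)\to0$. Set
\[
v_l=\frac{u_l(x_l\Phi_{r_l}\cdot)-u_l(x_l)}{l\,(r_l/\phi(x_l))^\beta}.
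\]
We have $\osc_{B_1}v_l>1$. Also $\osc_{B_R(x)}v_l\le CR^\beta$ for $|x|<\phi(x_l)/(2r_l)$ and $1\le R\le2/r_l$. Summing over dyadic scales gives $|\cL_Rv_l|\le CR^{\beta(p-1)-sp}$ at these points, for $1\le R\le1/(2r_l)$. By Remark~\ref{rem_compact}, a subsequence converges to a nonconstant entire solution with $\omega(R)=O(R^\beta)$. Since $\beta<1$, this contradicts Proposition~\ref{prop_vertical}.
\end{proof}

\begin{lemma}\label{lem_max}
Let $A(x,y)\ge0$ be bounded and symmetric, and let $w\in W^{s,p}(B_{\rho+h+\tau})$ be bounded. Suppose that in $B_{\rho+h}$
\[
\cD_\tau(A\,\delta w)+\Lambda w\le b,\qquad\Lambda(x)\ge\lambda>0,\qquad\int A\,d\,K_\tau\,dy\le\Gamma,
\]
with a constant $b\ge0$ and with test functions in $W^{s,p}$. If $S=\sup_{B_{\rho+h+\tau}}w_+$, then
\[
\sup_{B_\rho}w\le k:=\lambda^{-1}(b+2S\Gamma/h).
\]
\end{lemma}

\begin{proof}
Let $\psi=2Sh^{-1}(|x|-\rho)_+$. The function $\varphi=(w-\psi-k)_+$ vanishes outside $B_{\rho+h/2}$, and $|\cD_\tau(A\,\delta\psi)|\le2S\Gamma/h$. Hence
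\[
0\le\langle\cD_\tau(A\,\delta(w-\psi)),\varphi\rangle\le\int(\lambda k-\Lambda w)\varphi\le-\lambda\int\varphi^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By scaling and covering, we may assume that $B_{16}\Subset\Omega$ and $\|u\|_{L^\infty(B_{16})}+\Tail(u;0,16)\le1$, and prove the estimate in $B_1$. We may also assume that $u$ is not a.e.\ constant on $\G$.

\emph{Step 1: a nondegenerate scale.} Let $P=\iota+1$ and $W(y)=(1+|y|)^{-Q-sp}$. For $x_*\in B_1$ put
\[
\Theta(r)=\osc_{B_r(x_*)}u+\Big(\int|u(x_*\Phi_ry)-u(x_*)|^{p-2}W(y)\,dy\Big)^{\frac1{p-2}} .
\]
We have $\Theta(1)\le C$ and $\Theta(r)\le C\Theta(2r)$. As $u$ is not constant and $sp\le p-2$, also $\liminf_{r\to0}\Theta(r)/r>0$. So there is a largest dyadic $r=r(x_*)\le1$ with $\Theta(r)\ge r^P$. Set
\[
U=r^{-P}\big(u(x_*\Phi_r\,\cdot)-u(x_*)\big).
\]
This is a solution in $B_{15}$, with $U(0)=0$ and $|U(y)|\le C(1+|y|)^P$ for $|y|<15/r$. For an integer $N\ge P(p-1)$ we get
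\begin{equation}\label{moments}
\int|U|^{p-2}W\le C,\qquad\int|U|^{p-1}(1+|y|)^{-N}W\le C,\qquad
\osc_{B_1}U+\Big(\int|U|^{p-2}W\Big)^{\frac1{p-2}}\ge1 .
\end{equation}

We shall prove that the Euclidean gradient of $U$ is bounded in $C^{0,\alpha}(B_1)$, uniformly in $u$ and $x_*$. This implies the theorem. Indeed, scaling back gives $|Xu(x_*)|\le Cr(x_*)$ and $[Xu]_{\alpha,B_{r(x_*)}(x_*)}\le C$. Given $x,y\in B_1$, we use the second bound if $d(x,y)<\max\{r(x),r(y)\}$, and the first otherwise.

For $\tau\le1$, write the equation in $B_{12}$ as
\begin{equation}\label{split}
\cL_\tau U+F_\tau(x,U(x))=0,\qquad F_\tau(x,t)=\int J(t-U(y))(K-K_\tau)(y^{-1}x)\,dy .
\end{equation}
By the first bound in \eqref{moments}, the function $F_\tau(x,t)-F_1(x,0)$ has Euclidean $C^{1,\nu}$ norm at most $C\tau^{-N'}$, for $x\in B_{12}$, bounded $t$, and some $N'$.

The function $h=F_1(\cdot,0)$ is smooth. By the second bound in \eqref{moments}, its horizontal derivatives of each order $\ge N$ are uniformly bounded in $B_{12}$. Let $h_*$ be the largest absolute value at $0$ of a horizontal derivative of $h$ of order less than $N$, including order zero. Integration along horizontal curves bounds each derivative of $h$ in $B_{12}$ by $C(1+h_*)$. If $h_*\ge1$, compactness applied to $h/h_*$ gives $\sup_{B_1}|h|\ge ch_*$. So $h$ has one sign, and $|h|\ge ch_*/2$, on a ball of fixed radius. Now $\cL_1U=-h+O(1)$, and \eqref{const}, rescaled to that ball, gives $h_*\le C$. Therefore
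\begin{equation}\label{Freg}
\|F_\tau\|_{C^{1,\nu}}\le C\tau^{-N'} .
\end{equation}

Lemma~\ref{lem_beta} now bounds $[U]_{\beta,B_6}$ for each $\beta<sp/(p-1)$. With the last inequality in \eqref{moments}, this gives $\int|U|^{p-2}W\ge c$. It follows that $\int|t-U|^{p-2}W\ge c$ for all $t$. For small $|t|$ this is a consequence of the previous bound, and for the other $t$ it comes from a small ball around $0$. Since $U$ is bounded in $B_6$, there are uniform constants $\lambda>0$ and $\tau_0\le\frac1{16}$ such that
\begin{equation}\label{react}
\partial_tF_\tau(x,t)\ge\lambda\quad\text{for }x\in B_4,\ |t|\le\sup_{B_6}|U|,\ \tau\le\tau_0 .
\end{equation}

\emph{Step 2: the Euclidean Lipschitz bound.} For $\|z\|$ small let $w=U(z\,\cdot)-U$. Subtracting \eqref{split} from its left translate, and using \eqref{Freg} and \eqref{react}, we obtain in $B_3$
\[
|\cD_\tau(A\,\delta w)+\Lambda w|\le C\tau^{-N'}\|z\|,\qquad\Lambda\ge\lambda,\qquad
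A=\int_0^1J'(\delta U+\theta\,\delta w)\,d\theta\le Cd^{\beta(p-2)} .
\]
Since $sp<p-1$, we can fix $\beta<sp/(p-1)$ with $a:=\beta(p-2)+1-sp>0$. Then $\int A\,d\,K_\tau\,dy\le C\tau^a$. Let $Z(\rho)=\sup_{B_\rho}|w|$ and $2\le\rho<\rho'\le3$. Lemma~\ref{lem_max}, applied to $\pm w$ with $\tau\le\min\{\tau_0,(\rho'-\rho)/2\}$, gives
\[
Z(\rho)\le C\tau^{-N'}\|z\|+\frac{C\tau^a}{\rho'-\rho}\,Z(\rho').
\]
Take $\tau=c(\rho'-\rho)^{\max\{1,1/a\}}$ with $c$ small. The iteration lemma yields $Z(2)\le C\|z\|$. Thus $U$ is Lipschitz on $\overline B_{3/2}$ in the Euclidean sense, hence also with respect to $d$.

\emph{Step 3: a recursive inequality.} Fix a right-invariant vector field $Y$, and put $w=YU\in L^\infty$. The quotients $w_t=t^{-1}(U(\exp(tY)\,\cdot)-U)$ are averages of left translates of $w$, and converge to $w$ a.e. Fix $x_0\in B_1$; in Steps~3 and~4 balls are centered at $x_0$. Put $r_j=2^{-j}\tau_0$ and
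\[
e_j=\osc_{B_{3r_j}}w,\qquad a_j=r_j^{-sp}\big(\osc_{B_{3r_j}}U\big)^{p-2}\le C,\qquad
\Lambda_j(x)=\partial_tF_{r_j}(x,U(x)),\qquad\lambda_j=\inf_{B_{r_j}}\Lambda_j\ge\lambda .
\]
Choose $\vartheta\in(0,1)$ with $\vartheta sp<1$ and $\nu':=\nu(1-\vartheta)>\alpha$. We claim that
\begin{equation}\label{recur}
e_{j+3}\le\frac C{\lambda_j}\Big(r_j^\nu+\sum_{i\le j}a_i^\vartheta\,2^{-(j-i)\nu'}e_i\Big).
\end{equation}

For a constant $k$, let $G_k(x)=k\Lambda_j(x)+(Y_xF_{r_j})(x,U(x))$. By \eqref{split}, as $t\to0$ we have, uniformly in $B_{r_j}$,
\[
\cD_{r_j}(A_t\,\delta w_t)+\Lambda_j(w_t-k)=-G_k+o(1).
\]
Here $A_t$ is the coefficient of Step~2 for $z=\exp(tY)$. For small $t$, on $B_{2r_j}\times B_{2r_j}$,
\[
A_t\le C\min\{d^{p-2},a_jr_j^{sp}\}\le C(a_jr_j^{sp})^\vartheta d^{sp(1-\vartheta)} .
\]
So Lemma~\ref{lem_max} may be used with $\Gamma=Ca_j^\vartheta r_j$.

Let $I=[\inf_{B_{3r_j}}w,\sup_{B_{3r_j}}w]$. Take for $k$ the point of $I$ nearest to the zero of the increasing function $k\mapsto G_k(x_0)$. If $k<\max I$, then $G_k(x_0)\ge0$. Lemma~\ref{lem_max} with $\rho=h=r_j/2$ and $\tau=r_j$ then gives, as $t\to0$,
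\[
\sup_{B_{r_j/2}}(w-k)\le\lambda_j^{-1}\Big(\osc_{B_{r_j}}G_k+Ca_j^\vartheta e_j\Big).
\]
If $k=\max I$, this bound is trivial. The same argument bounds $k-w$.

It remains to estimate the oscillation of $G_k$. By left invariance,
\[
G_k(x)=k\Lambda_0(x)+(Y_xF_{r_0})(x,U(x))+\sum_{i=1}^j\int(k-w(y))\,J'(\delta U)\,(K_{r_{i-1}}-K_{r_i})\,dy .
\]
By \eqref{Freg}, the first two terms oscillate by at most $Cr_j^\nu$ on $B_{r_j}$. In the $i$-th integral, $|k-w(y)|\le e_i$. The function $y\mapsto J'(\delta U)(K_{r_{i-1}}-K_{r_i})$ has $L^1$ norm at most $Ca_i$. As $x$ ranges over $B_{r_j}$, it varies in $L^1$ by at most $Cr_i^{p-2-sp}(r_j/r_i)^\nu\le C2^{-(j-i)\nu}$. A weighted geometric mean of these two bounds proves \eqref{recur}.

\emph{Step 4: counting the scales.} Fix a small $\eta>0$, and call an index $i$ \emph{active} if $a_i\ge\eta$. For such $i$, the oscillation $\omega_i$ of $U$ on $B_{3r_i}$ is at least $\eta^{1/(p-2)}r_i$, because $sp\le p-2$. Let $j\ge i$ and $x\in B_{r_j}$. Since $U$ is Lipschitz, there is a ball of radius $c_\eta r_i$ on which $|U-U(x)|\ge\omega_i/4$. Its points lie at distance between $c_\eta r_i$ and $5r_i$ from $x$. If $c_\eta r_i\ge r_j$, this ball contributes at least $c'_\eta>0$ to $\Lambda_j(x)$. These balls have overlap at most $C_\eta$. So there is $n=n(\eta)$ such that $\lambda_j\ge\eta^{-\vartheta}$ whenever more than $n$ indices $i\le j$ are active.

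Let $\mathcal I$ consist of the first $n$ active indices, or of all of them if there are fewer. For $i\le j$ we have $a_i^\vartheta/\lambda_j\le C\eta^\vartheta$ if $i\notin\mathcal I$, and $a_i^\vartheta/\lambda_j\le C$ in any case. Put $Z_j=\max_{i\le j}2^{i\alpha}e_i$. If $\eta$ is fixed small enough, \eqref{recur} gives
\[
Z_j\le C+\tfrac12Z_j+C\sum_{i\in\mathcal I,\ i<j}Z_i .
\]
Hence $Z_j\le(1+2C)^{n+1}$ for all $j$. Thus $\osc_{B_\rho(x_0)}YU\le C\rho^\alpha$ for all $x_0\in B_1$ and $\rho\le\tau_0$. The right-invariant fields form a smooth frame of $\G$, so the bound required in Step~1 follows.
\end{proof}

\section{Proof of the optimality}

\begin{proof}[Proof of Proposition~\ref{prop_sharp}]
Let $e\in\R^{n_1}$ be a unit vector. We take $u(x)=V(e\cdot\bar x)$, with $V$ bounded and Lipschitz. The image of $K(z)\,dz$ under $z\mapsto e\cdot\bar z$ is even and homogeneous, so it equals $c|h|^{-1-sp}dh$. Consider
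\[
g(t)=c\int_0^\infty\big[J(V(t)-V(t+h))+J(V(t)-V(t-h))\big]h^{-1-sp}\,dh .
\]
If the integral of the absolute value is bounded for a.e.\ $|t|<\frac14$, then $\cL u=g(e\cdot\bar x)$ weakly in $B_{1/4}$. To see this, truncate the weak formulation to $|e\cdot\bar z|>\e$ and let $\e\to0$. Put $\gamma_0=\min\{1,p-1\}$.

Suppose $sp<p-1$, and take $V(t)=\min\{|t|,1\}$. Since $\gamma<1$ and $\gamma\le p-1-sp$, we have $\gamma<\gamma_0$. For dyadic $r\le1$, the part of the integral with $r/2<h<r$ is bounded by $Cr^{p-1-sp}$, also with absolute values inside. It varies by at most $Cr^{\gamma}(\rho/r)^{\gamma_0}$ on intervals of length $\rho\le r$. The part with $h>1$ is bounded and $\gamma_0$-H\"older. Summing over $r$, we find that $g$ is bounded and $[g]_\gamma<\infty$.

The remaining case is $sp=p-1$ and $\gamma=0$. Take $V(t)=t(2+\sin\log|t|)$ for $|t|\le1$, and $V(t)=2\operatorname{sign}t$ otherwise. Then $V$ is odd, with $\frac12\le V'\le4$ and $|V''|\le2/|t|$ for $0<|t|<1$. Let $0<|t|<\frac14$. For $h<|t|/2$, the bracket is at most $Ch^p/|t|$ in absolute value. For $h\ge|t|/2$ we have $V(t\pm h)-V(t)=\pm V(h)+O(|t|)$, so the bracket is at most $Ch^{p-1}(|t|/h)^{\gamma_0}$. Both bounds have integral at most $C$ against $h^{-p}\,dh$ on the respective ranges. So $g$ is bounded.

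In both cases $V$ is not differentiable at $0$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BS1} A. Biswas, A. Sen, Improved H\"older regularity of fractional $(p,q)$-Poisson equation with regular data, arXiv:2507.09920.

\bibitem{BS2} A. Biswas, A. Sen, $C^{1,\alpha}$-regularity for fractional $p$-harmonic functions with $1<p<2$, arXiv:2612.28178.

\bibitem{BT} A. Biswas, E. Topp, Lipschitz regularity of fractional $p$-Laplacian, \emph{Ann. PDE} 11 (2025).

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli, F. Uguzzoni, \emph{Stratified Lie Groups and Potential Theory for their Sub-Laplacians}, Springer, 2007.

\bibitem{BLS} L. Brasco, E. Lindgren, A. Schikorra, Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case, \emph{Adv. Math.} 338 (2018), 782--846.

\bibitem{CCV} L. Caffarelli, C. H. Chan, A. Vasseur, Regularity theory for parabolic nonlinear integral operators, \emph{J. Amer. Math. Soc.} 24 (2011), 849--869.

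\bibitem{CD} G. Choquet, J. Deny, Sur l'\'equation de convolution $\mu=\mu*\sigma$, \emph{C. R. Acad. Sci. Paris} 250 (1960), 799--801.

\bibitem{DKP} A. Di Castro, T. Kuusi, G. Palatucci, Local behavior of fractional $p$-minimizers, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016), 1279--1299.

\bibitem{FZ} Y. Fang, C. Zhang, Regularity theory for nonlocal equations with general growth in the Heisenberg group, arXiv:2307.01743.

\bibitem{FZZ} Y. Fang, C. Zhang, J. Zhang, Local regularity for nonlocal double phase equations in the Heisenberg group, arXiv:2305.11690.

\bibitem{GJ} D. Giovagnoli, D. Jesus, H\"older gradient estimates for $(s,p)$-Poisson equations with measurable and H\"older data, arXiv:2610.12012.

\bibitem{GJS} D. Giovagnoli, D. Jesus, L. Silvestre, $C^{1+\alpha}$ regularity for fractional $p$-harmonic functions, arXiv:2509.26565.

\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

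\bibitem{IS} C. Imbert, L. Silvestre, $C^{1,\alpha}$ regularity of solutions of some degenerate fully non-linear elliptic equations, \emph{Adv. Math.} 233 (2013), 196--206.

\bibitem{Kar} D. Kar, Optimal in tail H\"older estimates for weak solutions of the nonlocal parabolic $p$-Laplace equations on the Heisenberg group, arXiv:2602.10612.

\bibitem{LOS} H.-S. Lee, J. Ok, K. Song, $C^{1,\alpha}$-regularity of weak solutions to the fractional $p$-Laplace equation in the full parameter range, arXiv:2612.21576.

\bibitem{MPPP} M. Manfredini, G. Palatucci, M. Piccinini, S. Polidoro, H\"older continuity and boundedness estimates for nonlinear fractional equations in the Heisenberg group, \emph{J. Geom. Anal.} 33 (2023), Art.~77.

\bibitem{MT} D. Mukherjee, V. Tewary, Equivalence of weak and viscosity solutions for nonlocal $p$-Laplace type equations on the Heisenberg group, arXiv:2607.03122.

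\bibitem{MZ} S. Mukherjee, X. Zhong, $C^{1,\alpha}$-regularity for variational problems in the Heisenberg group, \emph{Anal. PDE} 14 (2021), 567--594.

\bibitem{PP} G. Palatucci, M. Piccinini, Nonlocal Harnack inequalities in the Heisenberg group, \emph{Calc. Var. Partial Differential Equations} 61 (2022), Art.~185.

\bibitem{RS} X. Ros-Oton, J. Serra, Regularity theory for general stable operators, \emph{J. Differential Equations} 260 (2016), 8675--8715.

\bibitem{Sav} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007), 557--578.

\bibitem{Zh} C. Zhang, Gradient H\"older regularity for singular fractional $p$-Laplace equations, arXiv:2608.16243.

\end{thebibliography}
\end{document}
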